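\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.05in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\Y}{\mathcal Y}
\newcommand{\B}{\mathcal B}
\newcommand{\C}{\mathcal C}
\newcommand{\F}{\mathcal F}
\newcommand{\sL}{\mathcal L}
\newcommand{\K}{\overline{\mathcal K}}
\newcommand{\fB}{\mathfrak B}
\newcommand{\fS}{\mathfrak S}
\newcommand{\fT}{\mathfrak T}
\newcommand{\CC}{\mathbb C}
\newcommand{\wh}{\widehat}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\lla}{\langle\!\langle}
\newcommand{\rra}{\rangle\!\rangle}

\title{A quantum Leray--Hirsch theorem for orbifold fiber bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}
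\begin{document}

\begin{abstract}
Let $\Y\to\B$ be a fiber bundle whose base and fiber are smooth projective Deligne--Mumford stacks and whose structure group is a linear algebraic group. We construct a finite \'etale cover $\wh\Y$ of $\B$ with a flat gerbe $c$. In all genera, the $c$-twisted Gromov--Witten theory of $\wh\Y$ is a direct factor of that of $\Y$, up to a Givental transformation that depends only on the fiber and the structure group. It is the only factor exactly when the quantum cohomology of the fiber is semisimple. For banded gerbes the transformation is trivial, and the formula is that of Tang and Tseng.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{Gerbes and fiber bundles}
The simplest fiber bundles of stacks are gerbes, whose fiber is the classifying stack $BN$ of a finite group. Following a prediction of \cite{HHPS}, made precise in \cite{TT1}, Tang and Tseng \cite{TT2} showed that the Gromov--Witten theory of a banded gerbe is a sum of twisted theories of its base, indexed by the irreducible representations of $N$. They read this as a quantum Leray--Hirsch theorem. We show that it is a zero-dimensional case of a theorem on bundles with an arbitrary orbifold fiber.

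An \emph{orbifold} will be a smooth proper Deligne--Mumford stack over $\CC$ with projective coarse space. Generic stabilizers are allowed. Let $G$ be a linear algebraic group, not necessarily connected or reductive. Let $\F\to BG$ be a smooth proper morphism whose fiber $F$ is an orbifold. Let $\ell$ be the first Chern class of a line bundle on $\F$ that is ample on the coarse space of $F$. For an orbifold $\B$ and a morphism $\B\to BG$, we call
\[
\Y=\B\times_{BG}\F\longrightarrow\B
\]
a \emph{fiber bundle} with fiber $F$. Orbifolds are quotient stacks \cite{Kr}, so after replacing $G$ by $G\times GL_r$ we may and do assume that $\B\to BG$ is representable. Every gerbe with finite group is such a bundle, see Section \ref{sec:gerbes}.

\subsection{Gromov--Witten theory}
Let $K$ be the Novikov field of series $\sum a_iq^{r_i}$ with $a_i\in\CC$ and real $r_i\to\infty$. It is algebraically closed. A \emph{flat gerbe} on a stack $X$ is a class $c\in H^2(X,K^\times)$. The construction of \cite{PRY} works with $K^\times$ in place of $U(1)$. It gives a rank one local system $\sL_c$ on the inertia stack $IX$, paired with its pullback under the inversion $\iota$. It also gives a trivialization $\theta_c$ of $\bigotimes ev_j^*\sL_c$ on moduli of maps from twisted curves to $X$. This is the holonomy of $c$. It is compatible with gluing, and on an unmarked smooth curve it is the value of $c$ on the fundamental class.

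Fix a flat gerbe $\alpha$ on $\F$ with values in $\CC^\times$. Fix an even class $t$, involving only positive powers of $q$, on the relative inertia stack of $\F\to BG$ with coefficients in $\sL_\alpha$. One may take $\alpha$ trivial and $t=0$. Put $H=H^\bullet(I\Y,\sL_\alpha)$, with pairing $\int_{I\Y}a\cdot\iota^*b$.

Let $n\ge1$ and $\beta\in H_2(\B,\mathbb Q)$, with $\beta\neq0$ or $2g-2+n>0$. Write $\K$ for moduli of twisted stable maps. For $a_j\in H[[z]]$ set
\[
\lla a_1,\dots,a_n\rra^{\Y}_{g,n,\beta}
=\sum_{m\ge0}\sum_{d\mapsto\beta}\frac{q^{\ell\cdot d}}{m!}\int_{[\K_{g,n+m}(\Y,d)]^{vir}}
\theta_\alpha\Big(\prod_{j\le n}ev_j^*a_j(\bar\psi_j)\prod_{i>n}ev_i^*t\Big).
\]
Here $\bar\psi_j=p^*\psi_j$, where $p$ is the natural map to $\K_{g,n}(\B,\beta)$. Varying $\alpha$ and $t$ separates the degrees $d$ and the extra insertions.

Taking $\B$ to be a point and $(g,n)=(0,3)$ defines the quantum cohomology algebra $V_1$ of $F$, on which $\pi_0G$ acts. Let $\wh F$ index the \emph{simple} factors of $V_1$, that is, the nonzero idempotents $e_\rho$ with $e_\rho V_1=Ke_\rho$. Define the \emph{dual} of $\Y$ and a locally constant function on it by
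\[
\wh\Y=\B\times_{BG}[\wh F/G],\qquad \nu(\rho)=(e_\rho,e_\rho).
\]
For a flat gerbe $c$ on $\wh\Y$, give $\wh H=H^\bullet(I\wh\Y,\sL_c)$ the pairing $\int\nu\,a\cdot\iota^*b$. Let $\kappa(az^k)$ be the integral of $f^*a\cdot c_1(\omega_{\log})^k$ along the universal curve, where $f$ is the universal map. For $\varphi\in H^\bullet(\wh\Y)[[z]]$ of total degree at least $4$, with $\deg z=2$, set
\[
\la a_1,\dots,a_n\ra^{\wh\Y,c}_{g,n,\beta}
=\sum_{\hat\beta\mapsto\beta}\int_{[\K_{g,n}(\wh\Y,\hat\beta)]^{vir}}\nu^{1-g}e^{\kappa(\varphi)}\,\theta_c\Big(\prod_jev_j^*a_j(\psi_j)\Big).
\]

We also need Givental's action \cite{Gi,PPZ}. Let $H_1,H_2$ be spaces with nondegenerate pairings, whose inverse tensors are $\Delta_1,\Delta_2$. A $K[[z]]$-linear isomorphism $J(z):H_1[[z]]\to H_2[[z]]$ is \emph{symplectic} if $(J(z)a,J(-z)b)=(a,b)$. Correlators on $H_2$ then give correlators on $H_1$,
\[
J^*\la a_1,\dots,a_n\ra_{g,n,\beta}=\sum_\Gamma\frac1{|\mathrm{Aut}\,\Gamma|}\prod_v\la\cdots\ra_{g(v),n(v),\beta(v)} .
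\]
The sum is over the dual graphs of stable maps to $\B$ of type $(g,n,\beta)$. The $j$-th leg carries $J(z)a_j(z)$, and each edge carries $\big(\Delta_2-(J(z)\otimes J(z'))\Delta_1\big)/(z+z')$.

\subsection{Results}
\begin{theorem}\label{thm:main}
For every fiber bundle $\Y\to\B$ there are a flat gerbe $c$ on $\wh\Y$, a class $\varphi$, a space $H'$ with a nondegenerate pairing, and a symplectic isomorphism
\[
I(z):H[[z]]\longrightarrow(\wh H\oplus H')[[z]].
\]
They are induced by universal data that depend only on $(\F\to BG,\ell,\alpha,t)$. The following hold for all $(g,n,\beta)$ as above.
\begin{enumerate}
\item[(a)] Let $a_j\in(\wh H\oplus H')[[z]]$ have components $\hat a_j\in\wh H[[z]]$, and suppose $a_1=\hat a_1$. Then
\[
(I^{-1})^*\lla a_1,\dots,a_n\rra^\Y_{g,n,\beta}=\la\hat a_1,\dots,\hat a_n\ra^{\wh\Y,c}_{g,n,\beta}.
\]
In particular, the mixed correlators of $\wh H$ and $H'$ vanish.
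\item[(b)] We have $H'=0$ if and only if $V_1$ is semisimple. In that case
\[
\lla a_1,\dots,a_n\rra^\Y_{g,n,\beta}=I^*\la a_1,\dots,a_n\ra^{\wh\Y,c}_{g,n,\beta}.
\]
\end{enumerate}
\end{theorem}

We add several remarks.
\begin{enumerate}
\item For $F=BN$ we have $\wh F=\wh N$, $\nu=(\dim V_\rho/|N|)^2$ and $\varphi=0$, and only the graph without edges contributes. For a banded gerbe, (b) is then \cite[Theorem 1.1]{TT2}, with the same $c$ and $I$; see Section \ref{sec:gerbes}.

\item The hypothesis of (b) cannot be weakened. For $\B$ a point and $(g,n)=(0,3)$, any formula of that shape makes $V_1$ semisimple. The hypothesis holds at $t=0$ for projective spaces, quadrics and Grassmannians. So (b) covers Brauer--Severi, quadric and Grassmann bundles over every orbifold. Whenever it holds, the universal data are determined in genus zero (Proposition \ref{prop:genus0}).

\item Ordinary descendants reduce to $\bar\psi_j$ by the comparison of \cite{KM}, applied to $p$. One replaces $a_j$ by $[S(z)a_j(z)]_+$, where $S$ is the two-point series of genus zero curves in the fibers. As usual, $\kappa$-classes can be traded for extra descendant insertions.

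\item Apart from \cite{TT2} and the earlier abelian cases such as \cite{AJT}, the closest results are the following. For $\B$ a point, (b) is the Givental--Teleman formula \cite{Te}. Coates, Givental and Tseng \cite{CGT} treat split toric bundles over manifolds in all genera. In genus zero there are results on toric bundles \cite{Br,LLW,Ko}, projective bundles \cite{IK} and flag bundles \cite{CK}. Virasoro constraints pass from a projective manifold to its projective bundles \cite{OA}. Theorem \ref{thm:main} needs no torus action and allows monodromy. It also allows stabilizers in both base and fiber, and the gerbe $c$ then affects the twisted sectors.

\item The theorem does not compute the complementary factor $H'$. It also does not cover smooth proper families that have no linear structure group.
\end{enumerate}

\subsection{Idea of proof}
Counting sections of $F$-bundles defines cohomology classes on the stack of twisted curves with a $G$-bundle. As in Behrend's product formula \cite{Be}, these classes compute the pushforward of the virtual classes of $\Y$ to the moduli of maps to $\B$. They satisfy a gluing axiom, and we determine their simple part from that axiom.

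In degree zero the simple part is the holonomy of a flat gerbe. This step adapts ideas from homotopy field theory \cite{Tu,BTW}. In higher degrees we follow the strategy of Teleman \cite{Te}: pass to infinite genus, solve the problem on smooth curves, and extend over the boundary using the Euler classes of the strata. A theorem of Galatius and Randal-Williams \cite{GRW} replaces the theorems of Harer and Madsen--Weiss. This is what permits a disconnected $G$ and twisted markings.

\subsection{Plan of the paper}
Section \ref{sec:decomp} deduces Theorem \ref{thm:main} from two theorems, which are proven in Sections \ref{sec:push} and \ref{sec:class}. Section \ref{sec:data} identifies the data for gerbes and for semisimple fibers. Appendix \ref{app} contains the stable cohomology computation.

\subsection{Notations and conventions}
Cohomology is singular cohomology with coefficients in $K$, and $H^\bullet$ is the product over all degrees. Koszul signs are suppressed. Twisted curves are balanced and have no chosen sections of the marked gerbes \cite{AV,AGV}. The classes $\psi_j$ come from coarse curves. We identify the cohomology of an inertia stack with that of its rigidification. These conventions give the same invariants as the weighted virtual classes of \cite{TT2}.

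For virtual classes we use \cite{Kh}. A proper quasi-smooth morphism $s$ of Deligne--Mumford type has a Gysin map $s_*$ in cohomology. It is compatible with composition and derived base change, and it corresponds to proper pushforward after capping with virtual classes.

\section{Decomposition of GW-invariants}\label{sec:decomp}

\subsection{Field theories over $BG$}
Let $Z(\gamma)$ denote the centralizer of $\gamma\in G$, and put
\[
\bar I=\coprod_{(\gamma)}B\big(Z(\gamma)/\la\gamma\ra\big),
\]
where $(\gamma)$ runs over the conjugacy classes of finite order. The fiber $F_\gamma$ of $I\F\to IBG$ over $\gamma$ is an orbifold. The spaces $V_\gamma=H^\bullet(F_\gamma,\sL_\alpha)$ form a local system $V$ on $\bar I$.

The monodromy of $\sL_\alpha$ is finite, so hard Lefschetz holds on $F_\gamma$. By Deligne's criterion \cite{De}, every class in $V_\gamma$ therefore extends to a $Z(\gamma)^0$-equivariant class. Choose the extensions linearly, and $\pi_0Z(\gamma)$-equivariantly by averaging. The classical Leray--Hirsch theorem gives
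\[
H=H^\bullet(I\B,V).
\]
Fiber integration gives a pairing $\eta$ between $V$ and $\iota^*V$ with values in $H^\bullet(\bar I)$. Its degree zero part $\eta_0$ is the Poincar\'e pairing of $F_\gamma$, so $\eta$ has an inverse $\eta^{-1}$.

Let $\fB_{g,n}$ be the smooth stack of connected twisted prestable curves $\C$ with a $G$-bundle $P$ such that $\C\to BG$ is representable. It has evaluation maps to $\bar I$. For a prestable graph $\Gamma$, let $\fB_\Gamma$ be the fiber product of the stacks $\fB_{g(v),n(v)}$ over one copy of $\bar I$ for each edge. The gluing map $\xi_\Gamma:\fB_\Gamma\to\fB_{g,n}$ is finite and unramified \cite[Section 5]{AGV}. A node of index $r$ contributes a normal line with Chern class $-(\psi+\psi')/r$. Write $\xi_{\Gamma!}=(\prod_er_e)\,\xi_{\Gamma*}$.

\begin{definition}
A \emph{field theory} for $\eta$ is a collection of even, $S_n$-invariant classes
$\Omega_{g,n}\in H^\bullet(\fB_{g,n},\bigotimes_jev_j^*V^\vee)$
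satisfying the following gluing axiom. For every one-edge graph $A$, the class $\xi_A^*\Omega$ is the contraction of the classes at the vertices of $A$ with $\eta^{-1}$.
\end{definition}

Here is an example. Let $c$ and $\varphi$ be given on $[\wh F/G]$. Suppose that the direct image of $\sL_c$ is an $\eta_0$-orthogonal summand of $V$, on which $\eta_0$ is $\nu$ times the canonical pairing. Lifts of $\C\to BG$ to $[\wh F/G]$ form a finite \'etale cover of $\fB_{g,n}$. Put
\begin{equation}\label{eq:hat}
\wh\Omega_{g,n}=\sum_{\text{lifts}}\nu^{1-g}\,\theta_c\,e^{\kappa(\varphi)},
\end{equation}
extended by zero on the orthogonal complement. The $\kappa$-classes are additive under gluing, and a node contributes $\nu^{-1}$. So $\wh\Omega$ is a field theory for $\eta_0$.

\subsection{The $R$-matrix action}
Let $\eta_1,\eta_2$ be pairings as above. An invertible even element $R(z)\in H^\bullet(\bar I,\mathrm{End}\,V)[[z]]$ is \emph{symplectic from $\eta_1$ to $\eta_2$} if $(R(z)\otimes R(-z))\eta_1^{-1}=\eta_2^{-1}$. For a field theory $\Omega$ for $\eta_2$, put
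\[
R^*\Omega=\sum_\Gamma\frac1{|\mathrm{Aut}\,\Gamma|}\,\xi_{\Gamma!}\prod_v\Omega_{g(v),n(v)}.
\]
Here the legs carry $R(\psi)$ and the edges carry
\[
E_R=\frac{\eta_2^{-1}-(R(\psi)\otimes R(\psi'))\eta_1^{-1}}{\psi+\psi'} .
\]
The sum is finite in each cohomological degree.

\begin{lemma}\label{lem:action}
$R^*\Omega$ is a field theory for $\eta_1$, and $(R_1R_2)^*=R_2^*R_1^*$.
\end{lemma}
\begin{proof}
We argue as in \cite{PPZ}. Restrict to a one-edge graph $A$. If its node is not an edge of $\Gamma$, the intersection is transverse, and the gluing axiom puts $\eta_2^{-1}$ at the node. If it is an edge, the excess class multiplies $rE_R$ and gives $(R\otimes R)\eta_1^{-1}-\eta_2^{-1}$. The total is $(R\otimes R)\eta_1^{-1}$, as required.

The class $R_2^*R_1^*\Omega$ is a sum over graphs with two kinds of edges, carrying $E_{R_1}$ and $(R_1\otimes R_1)E_{R_2}$. These add up to $E_{R_1R_2}$.
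\end{proof}

\subsection{Two theorems}
\begin{theorem}\label{thm:push}
There is a field theory $\Omega$ for $\eta$, depending only on $(\F,\ell,\alpha,t)$ and the extensions chosen above, such that for every $\B$
\begin{equation}\label{eq:push}
\lla a_1,\dots,a_n\rra^\Y_{g,n,\beta}=\int_{[\K_{g,n}(\B,\beta)]^{vir}}\Omega_{g,n}\big(ev_1^*a_1(\psi_1),\dots,ev_n^*a_n(\psi_n)\big).
\end{equation}
\end{theorem}

Following Costello \cite{Co}, let $\fB^w_{g,n}\to\fB_{g,n}$ be the \'etale stack in which each irreducible component $v$ has a weight $w(v)\in\mathbb Z_{\ge0}$. Weights add when nodes are smoothed, and we require
\[
\chi(v):=2g(v)-2+n(v)+3w(v)>0 .
\]
The degrees of an ample line bundle on the coarse space of $\B$ lift $\K_{g,n}(\B,\beta)\to\fB_{g,n}$ to $\fB^w_{g,n}$.

\begin{theorem}\label{thm:class}
For the theory $\Omega$ of Theorem \ref{thm:push} there exist
\begin{enumerate}
\item an $\eta_0$-orthogonal decomposition $V=V^s\oplus V'$, with $V'=0$ if and only if $V_1$ is semisimple;
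\item data $c,\varphi$ as in \eqref{eq:hat}, for which $V^s$ is the direct image of $\sL_c$;
\item an element $R$, symplectic from $\eta$ to $\eta_0$, with constant term $1$.
\end{enumerate}
They satisfy $(R^{-1})^*\Omega=\wh\Omega$ on $\fB^w_{g,n}$ whenever at least one input lies in $V^s$.
\end{theorem}

\subsection{Proof of Theorem \ref{thm:main}}
Pull back $c$ and $\varphi$ to $\wh\Y$. Then $H^\bullet(I\B,V^s)=\wh H$. Put $H'=H^\bullet(I\B,V')$, with the pairing induced by $\eta_0$, and let $I(z)$ be the action of $R(z)$ on $H^\bullet(I\B,V)$. Pushing forward along the diagonal of $I\B$ sends $\eta^{-1}$ and $\eta_0^{-1}$ to the inverse pairings of $H$ and of $\wh H\oplus H'$. Hence $I$ is symplectic.

The splitting axiom for $\B$ \cite[Section 5.3]{AGV} identifies the pullback of $[\K_{g,n}(\B,\beta)]^{vir}$ along $\xi_\Gamma$ with the product of the virtual classes at the vertices, cut by the diagonals of the rigidified inertia. The factors $r_e$ in $\xi_{\Gamma!}$ turn these into diagonals of $I\B$. So integration against virtual classes turns $R^*$ into $I^*$, and $(R^{-1})^*$ into $(I^{-1})^*$.

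The stack of stable maps to $\wh\Y$ is the pullback of the cover of lifts in \eqref{eq:hat}, and its virtual class is pulled back from $\K_{g,n}(\B,\beta)$. So $\wh\Omega$ integrates to $\la\ \ra^{\wh\Y,c}$. Part (a) now follows from Theorems \ref{thm:push} and \ref{thm:class}.

If $V_1$ is not semisimple, then $1-\sum e_\rho$ gives a nonzero element of $H'$. If it is semisimple, then $V'=0$, and Lemma \ref{lem:action} gives $\Omega=R^*\wh\Omega$ on $\fB^w_{g,n}$ for $n\geq1$. This proves (b). \qed

\section{Proof of Theorem \ref{thm:push}}\label{sec:push}

\subsection{Contractions}
Let $\fT$ be the stack of objects $(\C,P)\in\fB_{g,n}$ together with a twisted curve $\C'$ of genus $g$ with $n+m$ markings and a morphism $u:\C'\to\C$. We impose three conditions:
\begin{enumerate}
\item the coarse map $C'\to C$ has degree one over every component;
\item it preserves the first $n$ markings;
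\item $u^*P$ has trivial monodromy at the last $m$ markings.
\end{enumerate}
The coarse map then contracts only trees of rational curves.

\begin{lemma}\label{lem:contr}
We have $Ru_*\mathcal O_{\C'}=\mathcal O_\C$. The map $(\C',u,P)\mapsto(\C',u^*P)$, from $\fT$ to the smooth stack of all twisted curves with a $G$-bundle, is \'etale.
\end{lemma}
\begin{proof}
Near a point of index $r$ write $\C=[U/\mu_r]$. The tree over this point carries a $\mu_r$-cover. The monodromies on each of its components have product $1$. By (3), they are generators along the chain joining the two branches, or joining the branch to the marking, and are trivial elsewhere. The cover of each component of the chain is thus a connected rational curve, and the cover is trivial off the chain. So the coarse space of $\C'\times_\C U$ arises from $U$ by inserting trees of rational curves. This proves the first claim.

Consider an infinitesimal deformation of $(\C',P')$, where $P'=u^*P$. The contraction $C'\to C$ deforms uniquely \cite{Be}. By representability, $P$ is affine over $C$. By the first claim, the derived direct image of $\mathcal O_{P'}$ on $C$ is $\mathcal O_P$. The direct image of the deformed $\mathcal O_{P'}$ is therefore a flat $G$-equivariant deformation of $\mathcal O_P$. It defines a deformation of $P$ and of $\C=[P/G]$. Any compatible deformation must be given by this direct image, which proves uniqueness.
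\end{proof}

\subsection{Pushforward of virtual classes}
Let $\fS\to\fT$ be the derived stack of lifts of $\C'\to BG$ to $\F$ for which $\C'\to\C\times_{BG}\F$ is a twisted stable map. Its relative tangent complex is $R\Gamma(\C',T_{\F/BG})$, so $s:\fS\to\fB_{g,n}$ is quasi-smooth.

Over an open substack of finite type in $\fB_{g,n}$, the degree $\ell\cdot d$ of the lift is bounded below. The part of $\fS$ with fixed $m$ and bounded $\ell\cdot d$ is proper and of Deligne--Mumford type over this open substack, by \cite{AV}. Hence
\[
\Omega_{g,n}(v_1,\dots,v_n)=\sum_{m,d}\frac{q^{\ell\cdot d}}{m!}\,s_*\theta_\alpha\Big(\prod_{j\le n}ev_j^*v_j\prod_{i>n}ev_i^*t\Big)
\]
converges on each such open substack. It defines a class on $\fB_{g,n}$, because homology commutes with increasing unions.

Stabilizing the composite map to $\B$ \cite[Section 9]{AV} gives
\[
\coprod_{d\mapsto\beta}\K_{g,n+m}(\Y,d)=\K_{g,n}(\B,\beta)\times_{\fB_{g,n}}\fS .
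\]
On the left we keep the components on which the last $m$ markings have trivial monodromy in $\B$. These are the components that meet the support of $t$. By Lemma \ref{lem:contr}, both sides have tangent complex $R\Gamma(\C',T_{\B/BG}\oplus T_{\F/BG})$ relative to $\fT$. So this is an identity of derived stacks, and base change gives \eqref{eq:push}.

\subsection{The gluing axiom}
Consider a node of $\C$ of index $r$. Over it lies a chain of nodes of $\C'$, of indices $r_i'$. The smoothing parameter of the coarse node is the product of those of the chain. By Lemma \ref{lem:contr}, the corresponding boundary branch of $\fB_{g,n}$ pulls back to $\sum_i(r'_i/r)D_i$ in $\fT$, where $D_i$ is the smooth branch of the $i$-th node.

Cut $\C'$ at the chosen node, whose index we call $r'$, and cut $\C$ at the node below it. A nodal twisted curve is the pushout of its partial normalization along the gerbe at the node \cite[Appendix A]{AGV}. So the part of $\fS$ over these branches is the derived fiber product of the stacks $\fS$ for the cut curve, taken over the rigidified inertia $\bar I\F$. The weights $q^{\ell\cdot d}/m!$ and $\theta_\alpha$ are multiplicative. Thus $\xi_A^*\Omega$ is obtained by inserting $r'/r$ times the relative diagonal of $\bar I\F\to\bar I$.

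Finally, $F_\gamma$ is a $\mu_{r'/r}$-gerbe over the fiber of $\bar I\F\to\bar I$. The inserted class is therefore $\eta^{-1}$. \qed

\section{Proof of Theorem \ref{thm:class}}\label{sec:class}

\subsection{The degree zero part}\label{sec:zero}
Let $\Omega^0$ be the degree zero part of $\Omega$. It is locally constant and satisfies the gluing axiom for $\eta_0$. Every topological bundle on a smooth twisted curve has a holomorphic structure, and the complex structures on the curve and the bundle form a connected family. So $\Omega^0$ is an invariant of oriented surfaces with $G$-bundles. We may cut along any circle on which the bundle is identified with a flat bundle of finite monodromy.

We write $\Omega(v;w)$ when there is an extra untwisted marking with a frame of $P$ and an input $w\in V_1$. The \emph{cylinder} of an element $\gamma$ of order $r$ is $[\mathbb P^1/\mu_r]$ with the flat bundle of monodromies $\gamma,\gamma^{-1}$.

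Apply \eqref{eq:push} with $(g,n)=(0,3)$. For $\B$ a point, it shows, together with the gluing axiom, that on trivial bundles $\Omega^0$ is the topological field theory of $V_1$. For $\B=B\la\gamma\ra$, the string equation gives $\Omega^0(v,v';1)=\eta_0(v,v')$ on the cylinder.

Define $w\cdot v$ by $\eta_0(w\cdot v,v')=\Omega^0(v,v';w)$ on the cylinder. By gluing, this makes $V_\gamma$ a unital $V_1$-module, and the action is self-adjoint. Put
\[
\eps=\sum_{\rho\in\wh F}e_\rho,\qquad V^s=\eps V,\qquad V'=(1-\eps)V .
\]
This proves (1).

On any connected smooth curve, two extra markings can be merged, which multiplies their inputs. An extra marking can also be merged with the $j$-th marking, and then its input acts on $v_j$. Split $e_\rho$ into two copies and move one around a loop with monodromy $x\in\pi_0G$. This gives $\Omega^0(v;e_\rho)=\Omega^0(v;e_\rho e_{x\rho})$.

Hence $\Omega^0(v;e_\rho)$ vanishes unless $\rho$ extends to a lift of the curve to $[\wh F/G]$. In that case it depends only on the components $e_\rho\cdot v_j$, with $\rho$ transported along the lift. In particular $e_\rho V_\gamma=0$ unless $\gamma$ fixes $\rho$.

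Fix $\rho$, with stabilizer $G_\rho$, and put $L_\gamma=e_\rho V_\gamma$ for $\gamma\in G_\rho$. For connected surfaces with $G_\rho$-bundles define
\[
\theta(v)=\nu^{g-1}\Omega^0(v;e_\rho),\qquad v_j\in L_{\gamma_j},
\]
and extend multiplicatively to disconnected surfaces. Then $\theta$ satisfies the gluing axiom for the pairing $\la\ ,\ \ra=\nu^{-1}\eta_0$.

\begin{lemma}\label{lem:gerbe}
There are a flat gerbe $c$ on $BG_\rho$ and an isomorphism $L\cong\sL_c$ under which $\theta=\theta_c$.
\end{lemma}
\begin{proof}
We have $L_1=Ke_\rho$ and $\la e_\rho,e_\rho\ra=1$. So on closed surfaces, $\theta$ is unchanged by surgery along a circle on which the bundle is trivialized. It equals $1$ on the sphere with the trivial bundle. Decomposing a bordism into handles shows that $\theta$ is a multiplicative function on the group $\Omega_2^{SO}(BG_\rho)=H_2(BG_\rho,\mathbb Z)$. It is therefore a character, and is given by a class $c\in H^2(BG_\rho,K^\times)$.

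Next we show that $L_\gamma$ is an even line. Join two cylinders at untwisted points and smooth the node. On the resulting sphere, $\theta$ equals $\la v_1,v_1'\ra\la v_2,v_2'\ra$. The family of cyclic covers with monodromies $(\gamma,\gamma^{-1},\gamma,\gamma^{-1})$ is connected, and is preserved by exchanging the first and third points. So this expression is graded symmetric in $v_1,v_2$. By nondegeneracy, $L_\gamma$ is even and has rank at most one. Gluing the two ends of a cylinder shows that the rank is the value of $\theta$ on the torus with monodromies $(\gamma,1)$. This torus bounds, so the rank is one.

Put $M=L\otimes\sL_c^{-1}$ and $\theta'=\theta/\theta_c$. Choose a base point in each component of the rigidified inertia of $BG_\rho$. Consider surfaces whose markings are labelled by identifications with these base points. If $\Sigma_1$ and $\Sigma_2$ have the same labels, glue each of them to the mirror image of $\Sigma_1$. Since $\theta'=1$ on closed surfaces, we get $\theta'(\Sigma_1)=\theta'(\Sigma_2)\neq0$. Changing one identification on a cylinder shows that $M$ has trivial monodromy.

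Choose a generator of $M$ on each component. Now $\theta'$ is a homomorphism to $K^\times$ from a submonoid of the free abelian group on the components. It extends to the whole group because $K^\times$ is divisible. Rescaling the generators by this extension makes $\theta'=1$.
\end{proof}

Applying the lemma to one $\rho$ in each orbit defines $c$ on $[\wh F/G]$. It identifies $V^s$ with the direct image of $\sL_c$. The cylinder shows that the pairings match, and the one-pointed sphere shows that $e_\rho$ corresponds to $1$.

\subsection{Smooth curves}\label{sec:smooth}
A \emph{disc} on $(\C,P)$ is a holomorphically embedded closed unit disc, away from the markings and nodes, with a holomorphic trivialization of $P$ over it. Its center serves as the extra marking. Shrinking discs shows that, up to homotopy and in families, a disc is the same as an extra untwisted marking with a nonzero tangent vector and a frame of $P$.

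Sewing in a fixed two-holed torus with the trivial bundle adds a handle and produces a new disc. This operation is homotopic to attaching an elliptic curve at a node. So it pulls $\Omega(v;w)$ back to $\Omega(v;\mathsf hw)$, where $\mathsf h\in V_1$ is the handle element. We have $\mathsf he_\rho=\nu^{-1}e_\rho$. For $w\in\eps V_1$, the classes $\Omega(v;\mathsf h^{-h}w)$ on curves with $h$ added handles are therefore compatible. They define a class on the telescope of the sewing maps.

We will use the following \emph{smoothing principle}. The normal circle bundle of a node is the boundary of a real oriented blow-up. Its map to $\fB_{g,n}$ is thus homotopic to a map that smooths this node and no other. A cohomological identity on the smoothed curves therefore holds on the circle bundle. By the Gysin sequence, it holds on the nodal curves modulo $\psi+\psi'$. The same is true on telescopes, since the circle bundles are compatible with sewing.

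Let $\tilde I_\gamma$ be the universal cover of the component of $\bar I$ indexed by $\gamma$. A \emph{type} $\tau$ is a connected component of the stack of smooth objects $(\C,P)$ with a disc and a lift of each $ev_j$ to $\tilde I_{\gamma_j}$. Let $\tau_\infty$ be its telescope. The component of $P$ containing the section over the disc is a reduction of $P$ to a subgroup $G_\tau$ of finite index. This defines classes $\kappa(a)$ for $a\in H^\bullet(BG_\tau)[z]$. By Proposition \ref{prop:stable},
\[
H^\bullet(\tau_\infty)=H^\bullet\Big(\prod_j\tilde I_{\gamma_j}\Big)[[\kappa,\psi_1,\dots,\psi_n]] .
\]
Let $u_j$ stand for $\psi_j$ together with the classes of positive degree on $\tilde I_{\gamma_j}$. The class defined by $\Omega(v;w)$ is then a power series $Z_\tau(\kappa,u)(v;w)$, with constant term $\Omega^0(v;w)$.

\begin{lemma}\label{lem:Z}
Let $w\in\eps V_1$.
\begin{enumerate}
\item Let $\tau^+$ arise from $\tau$ by adding an untwisted marking next to the disc, framed by the disc. With the variables of the new marking set to zero,
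\[
Z_{\tau^+}(v,w';w)=Z_\tau(v;ww').
\]
\item Let $\tau$ arise from $\tau'$ and $\tau''$ by gluing two markings, smoothing the node and forgetting the second disc. Then
\[
Z_\tau(\kappa'+\kappa'')(v',v'';w)=\big(Z_{\tau'}(\kappa')(v',\cdot\,;w)\otimes Z_{\tau''}(\kappa'')(v'',\cdot\,;\eps)\big)(\eta^{-1})\big|_{\psi''=-\psi'} .
\]
Here the classes from $\tilde I_\gamma$ at the two branches are identified.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Attach a fixed three-pointed sphere with the trivial bundle at the center of the disc, and use the gluing axiom. The resulting identity holds after adding any number of handles, so it holds for the power series.

(2) Add $h'$ and $h''$ handles to the two pieces, with inputs $\mathsf h^{-h'}w$ and $\mathsf h^{-h''}\eps$. On the smoothed curve, slide the second disc and its handles to the first disc. The input $\mathsf h^{-h''}\eps$ is $\pi_0G$-invariant, so it is unchanged. By (1), the class on the smoothed curves is $Z_\tau(v',v'';w)$. On the nodal curves it is the right-hand side, and the $\kappa$-classes add. Now apply the smoothing principle and let $h',h''\to\infty$. By Proposition \ref{prop:stable}, the cohomology of $\tau'_\infty\times_{\tilde I_\gamma}\tau''_\infty$ is the power series ring in all the variables involved.
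\end{proof}

\begin{proposition}\label{prop:smooth}
There are $\varphi\in H^\bullet([\wh F/G])[[z]]$, of total degree at least $4$, and an element $R$ as in Theorem \ref{thm:class}(3), such that for every type $\tau$
\begin{equation}\label{eq:smooth}
Z_\tau(v_1,\dots,v_n;e_\rho)=e^{\kappa(\varphi_\rho)}\,\Omega^0\big(R(\psi_1)v_1,\dots,R(\psi_n)v_n;e_\rho\big).
\end{equation}
Both sides are zero unless $G_\tau\subset G_\rho$.
\end{proposition}
\begin{proof}
\emph{Dependence on $\kappa$.} Let $\tau_0$ be the type of the unmarked sphere with the trivial bundle, so that $G_{\tau_0}=G^0$. Put $f_\rho(\kappa)=\nu^{-1}Z_{\tau_0}(\kappa)(e_\rho)$. Glue $\tau^+$ to $\tau_0^+$, and set the variables at the node to zero. Lemma \ref{lem:Z} gives
\begin{equation}\label{eq:cap}
Z_\tau(\kappa'+\kappa'')(v;e_\rho)=Z_\tau(\kappa')(v;e_\rho)\,f_\rho(\kappa'').
\end{equation}
For $\tau=\tau_0$ this says that $\log f_\rho$ is additive. Thus $f_\rho=e^{\kappa(\varphi_\rho)}$ for some $\varphi_\rho\in H^\bullet(BG^0)[[z]]$ of total degree at least $4$.

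Changing the trivialization on the disc by an element of $G$ commutes with sewing. So the family $(\varphi_\rho)$ is $\pi_0G$-equivariant, and it defines $\varphi$. The restriction $H^\bullet(BG_\tau)\to H^\bullet(BG^0)$ is injective. Putting $\kappa'=0$ in \eqref{eq:cap} therefore gives
\[
Z_\tau(\kappa)(v;e_\rho)=e^{\kappa(\varphi_\rho)}Z_\tau(0)(v;e_\rho).
\]

\emph{Dependence on $u_j$.} Let $\tau_\gamma$ be the type of the cylinder. Define $R^s$ by
\[
Z_{\tau_\gamma}(v,v';\eps)\big|_{\kappa=0,\,u_2=0}=\eta_0\big(R^s(\psi_1)v,v'\big).
\]
Its constant term is $\eps$. The group $Z(\gamma)$ acts by automorphisms of the flat bundle and fixes $\eps$, so $R^s$ descends from $\tilde I_\gamma$ to $\bar I$.

Glue the second end of a cylinder to the $j$-th marking of $\tau$. Set $\kappa''$ and the variables at the node to zero. The resulting type is again $\tau$, so Lemma \ref{lem:Z} gives
\begin{equation}\label{eq:leg}
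Z_\tau(\dots,v_j,\dots;w)=(Z_\tau|_{u_j=0})(\dots,R^s(\psi_j)v_j,\dots;w).
\end{equation}
Doing this for all $j$ proves \eqref{eq:smooth} with $R^s$ in place of $R$. Applying \eqref{eq:leg} to the second marking of $\tau_\gamma$ shows that $\eps R^s=R^s$.

\emph{The symplectic condition.} Glue two cylinders along their first ends. Keep the variables at the node and set all others to zero. Lemma \ref{lem:Z} gives
\[
(R^s(z)\otimes R^s(-z))\eta^{-1}=(\eps\otimes\eps)\eta_0^{-1}.
\]
View $R^s$ as a map from $(V,\eta)$ to $(V,\eta_0)$, and let $\dagger$ denote the adjoint combined with $z\mapsto-z$. The last identity reads $R^sR^{s\dagger}=\eps$. So $\Pi=R^{s\dagger}R^s$ is a self-adjoint idempotent with $R^s(1-\Pi)=0$.

Put $U=R^s+(1-\eps)(1-\Pi)$. Then $U$ has constant term $1$. The operator $UU^\dagger$ preserves $V^s$ and $V'$, and it is the identity on $V^s$. Hence $R=(UU^\dagger)^{-1/2}U$ is symplectic and $\eps R=R^s$. Since $\Omega^0(v;e_\rho)$ depends only on the components $\eps v_j$, this proves \eqref{eq:smooth}.
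\end{proof}

\subsection{Nodal curves}
Put $\Xi=(R^{-1})^*\Omega$ and $D=\Xi-\wh\Omega$. Both $\Xi$ and $\wh\Omega$ are field theories for $\eta_0$. On smooth curves only the trivial graph contributes to $\Xi$, and $R$ restricts to $1$ at the center of a disc. So Lemma \ref{lem:gerbe} and Proposition \ref{prop:smooth} give
\begin{equation}\label{eq:base}
D(v;w)=0\quad\text{on smooth curves with a disc, for }w\in\eps V_1 .
\end{equation}
For both theories, sewing multiplies $w\in\eps V_1$ by $\mathsf h$. So $D(v;w)$ defines classes on telescopes.

We prove by induction on $k$ that $D$ vanishes on the open locus of weighted curves with at most $k$ nodes, whenever some input lies in $V^s$. For $k=-1$ there is nothing to prove.

\emph{Step 1: curves with a disc.} Let $U_\infty$ be the telescope of the stacks of weighted curves with a disc and at most $k$ nodes. We claim that $D(v;w)=0$ on $U_\infty$, for all $v$ and all $w\in\eps V_1$.

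Call the component containing the disc \emph{special}. Attach to a curve the pair
\[
\Big(\sum_{v\text{ not special}}\chi(v),\ \ \text{number of self-nodes of the special component}\Big),
\]
and order these pairs lexicographically. Smoothing a node on the special component strictly decreases the pair. Smoothing any other node preserves it, and so does sewing.

We obtain an exhaustive filtration of $U_\infty$ by a sequence of open subsets. Each successive difference $S$ is locally defined by keeping all nodes on the special component. Sewing is transverse to $S$, so the Gysin sequences pass to the telescope.

Each component of $S$ has a finite cover of the form $W\times_{\prod\tilde I_{\gamma_j}}\tau_\infty$. Here $\tau$ is the type of the normalized special component. The space $W$ records the connected components of its complement and the gluing conditions. The normal Euler class is a product of factors $-(\psi+\psi')/r$, each of which involves a class $\psi_j$ of $\tau_\infty$. By Proposition \ref{prop:stable} it is not a zero divisor.

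Moreover $D|_S=0$. Indeed, both theories restrict to contractions of their values on the pieces. They agree on the special component by \eqref{eq:base}, and there they vanish on inputs from $V'$. Every other piece meets the special component, so it receives an input from $V^s$. It has fewer than $k$ nodes, so the theories agree on it by induction.

Suppose that $D$ vanishes on one open set of the filtration. On the next one it is then $i_*y$ for a class $y$ on $S$. Restricting to $S$ shows that the Euler class kills $y$, so $y=0$. The claim follows, and it implies the same vanishing in each finite genus.

\emph{Step 2: removing the disc.} Suppose the last input $v_n$ lies in $V^s_\gamma$. Let $W$ be the finite cover of the locus with at most $k$ nodes on which $ev_n$ lifts to $\tilde I_\gamma$. At the last marking, attach a cylinder that carries a disc with input $\eps$. Give its free end the input $v_n$.

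Smoothing the new node gives a curve with a disc and at most $k$ nodes. By Step 1 and the smoothing principle, $D$ vanishes on $W\times_{\tilde I_\gamma}(\tau_\gamma)_\infty$ modulo $\psi_n+\psi'$. By Proposition \ref{prop:stable}, the quotient of the cohomology by this class is a power series ring over $H^\bullet(W)$. Set its variables to zero. By \eqref{eq:base}, both theories on the cylinder become $\eta_0(\,\cdot\,,v_n)$. The gluing axiom now gives $D(v_1,\dots,v_n)=0$ on $W$. Pullback to a finite cover is injective, so the induction is complete. \qed

\section{The universal data}\label{sec:data}

\subsection{Gerbes}\label{sec:gerbes}
Let $\Y\to\B$ be a gerbe with finite group $N$, and assume that $\B$ is connected. By \cite{Kr}, $\Y$ has a vector bundle on which all stabilizers act faithfully. A fiber of it gives an embedding $N\subset GL_r$. Let $\tilde G$ be the normalizer of $N$, and put $G=\tilde G/N$. The frames that carry the relative inertia onto $N$ form a $\tilde G$-bundle on $\Y$. Its quotient by $N$ descends to $\B$. This gives a representable map $\B\to BG$ with $\Y=\B\times_{BG}B\tilde G$.

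Take $\alpha$ trivial and $\ell=t=0$. Then $V_1$ is the center of the group algebra, $\wh F=\wh N$ and $\nu=(\dim V_\rho/|N|)^2$. The map $p$ contracts nothing, so $\bar\psi_j=\psi_j$. The map $s$ has virtual dimension zero and $V$ lies in degree zero, so $\Omega=\Omega^0$ and $\eta=\eta_0$. The construction in Proposition \ref{prop:smooth} gives $R=1$ and $\varphi=0$. All edge terms vanish.

Suppose that the gerbe is banded. Then $\tilde G$ may be replaced by $N\cdot Z$, where $Z$ is the centralizer of $N$ in $GL_r$. The group $G=Z/Z(N)$ is connected, and $\wh\Y=\wh N\times\B$. The class of the gerbe comes from the central extension $Z\to G$.

Lift the monodromies $\gamma_j$ to $Z$. This identifies $V_{\gamma_j}$ with the class functions on $N$. The obstruction to lifting a $G$-bundle to $Z$ with these monodromies is an element $\zeta\in Z(N)$. Its lifts to $\tilde G$ correspond to solutions of $\prod[x_i,y_i]=\zeta\prod h_j$ in $N$, up to conjugation. The Frobenius--Mednykh formula \cite[Appendix B]{TT2} gives
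\[
\Omega^0(\delta_1,\dots,\delta_n)=\sum_{\rho\in\wh N}\Big(\frac{\dim V_\rho}{|N|}\Big)^{2-2g}\frac{\chi_\rho(\zeta)}{\dim V_\rho}\prod_j\Big(\sum_{h\in N}\frac{\delta_j(h)\chi_\rho(h)}{\dim V_\rho}\Big).
\]
So in Lemma \ref{lem:gerbe} we may take for $c$ the image $c_\rho$ of the class of the gerbe under the central character of $\rho$. The isomorphism is given by the last factor, which is the map $I$ of \cite{TT1,TT2}. Theorem \ref{thm:main}(b) becomes
\[
\Big\la\prod_j\delta_j\psi_j^{a_j}\Big\ra^\Y_{g,n,\beta}=\sum_{\rho\in\wh N}\Big(\frac{\dim V_\rho}{|N|}\Big)^{2-2g}\Big\la\prod_jI(\delta_j)_\rho\psi_j^{a_j}\Big\ra^{\B,c_\rho}_{g,n,\beta},
\]
where the brackets are those of \cite{TT2}. This is the theorem of Tang and Tseng.

\subsection{Semisimple fibers}
\begin{proposition}\label{prop:genus0}
If $V_1$ is semisimple, then $\theta$, $\varphi$ and $R$ are determined by the genus zero classes $\Omega_{0,n}$ and the genus zero invariants of the orbifolds $[F/\la\gamma\ra]$.
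\end{proposition}
\begin{proof}
Every component of $G$ contains an element of finite order. So every surface can be cut into pieces of genus zero, and this determines $\theta$.

Write $R_\gamma(a,z)$ and $\varphi_\rho(a,z)$, with $a$ in the Lie algebra of a maximal torus of $Z(\gamma)^0$ and of $G^0$ respectively. By Theorem \ref{thm:class},
\begin{equation}\label{eq:open}
\Omega=\wh\Omega\big(R(\psi_1)\,\cdot\,,\dots,R(\psi_n)\,\cdot\,\big)\quad\text{on smooth curves.}
\end{equation}
Take $\B=B\la\gamma\ra$. The quantum cohomology of $[F/\la\gamma\ra]$ is then a product of centers of twisted group algebras, so it is semisimple. Compare \eqref{eq:open} with the Givental--Teleman formula in large genus, where the $\psi$- and $\kappa$-classes are independent. This shows that $R_\gamma(0,z)$ is a block of the matrix at the legs of that formula. That matrix is determined in genus zero \cite{Te}.

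Next take the bundle on a one-pointed $\mathbb P^1$ given by a cocharacter $\lambda$. Lift the rotation action so that it is trivial on the fiber at the marking, and let $z$ be the equivariant class $\psi_1$. Localization gives $\kappa(\varphi_\rho)=\varphi_\rho(\lambda z,-z)/z$, with the appropriate sign convention for $\lambda$. Since $R_1(0,z)$ is invertible, \eqref{eq:open} determines this series for every $\rho$ and $\lambda$.

Finally, twist the cylinder of $\gamma$ by a cocharacter $\lambda$ of $Z(\gamma)^0$. Then \eqref{eq:open} determines $R_\gamma(\lambda z,z)$ from $\theta$, $\varphi$ and $R_{\gamma^{-1}}(0,-z)$. Cocharacters are Zariski dense in the Lie algebra of the torus, so $\varphi$ and $R$ are determined.
\end{proof}

\appendix
\section{Stable cohomology}\label{app}
We use the following case of \cite[Theorem 1.5]{GRW}. Let $X$ be a connected space. Fix a nonempty closed oriented $1$-manifold with a map to $X$. Consider the moduli space of connected oriented surfaces with this boundary, equipped with an extension of the map that is surjective on $\pi_1$. Assume it is nonempty, and stabilize it by adding handles on which the map is null-homotopic. Then the Pontryagin--Thom map from the telescope to $\Omega^\infty(MTSO(2)\wedge X_+)$ is a homology isomorphism.

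Consequently, the rational cohomology of each component of the telescope is the free graded commutative algebra on the generalized Miller--Morita--Mumford classes of a basis of $H^{>2}(X\times BSO(2))$.

\begin{proposition}\label{prop:stable}
Let $\tau$ be a type, and let $W$ be a space with a map to $\prod_j\tilde I_{\gamma_j}$. Then
\[
H^\bullet\big(W\times_{\prod\tilde I_{\gamma_j}}\tau_\infty\big)=H^\bullet(W)[[\kappa,\psi_1,\dots,\psi_n]] .
\]
Here $\kappa$ stands for the classes $\kappa(a)$, where $a$ runs over a homogeneous basis of the part of $H^\bullet(BG_\tau)[z]$ of degree at least $4$.
\end{proposition}
\begin{proof}
Near a marking with monodromy $\gamma$ of order $r$, the pair $(\C,P)$ is isomorphic to the quotient of a disc by $\mu_r$, with its flat bundle. Up to homotopy, such isomorphisms form a torsor under $N_\gamma=(\CC^\times\times Z(\gamma))/\mu_r$. The map $N_\gamma\to Z(\gamma)/\la\gamma\ra$ has kernel $\CC^\times$. So a lift to $\tilde I_\gamma$ is a reduction to $N_\gamma^0$. The fiber of $BN^0_\gamma\to\tilde I_\gamma$ is $B\CC^\times$, whose cohomology is generated by $\psi$.

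The homotopy fiber of $\tau\to\prod BN^0_{\gamma_j}$ is connected, because the base is simply connected. It parametrizes objects with standard neighborhoods of all markings. Remove these neighborhoods and the disc. The complex structures on the surface that are standard near the boundary form a contractible space. The holomorphic structures on the bundle that are standard there form an affine space \cite{AB}.

Forgetting both identifies the homotopy fiber with a component of the moduli space above, for $X=BG_\tau$. The maps are surjective on $\pi_1$ by the definition of $G_\tau$, and sewing is the stabilization. The removed neighborhoods form a trivial family, so they do not contribute to fiber integrals of positive degree. Hence the classes $\kappa(a)$ restrict to free generators of the cohomology of the homotopy fiber of $\tau_\infty\to\prod BN^0_{\gamma_j}$. These classes are defined on all of $\tau_\infty$. After base change to $W$, two applications of the Leray--Hirsch theorem give the result.
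\end{proof}

\end{document}
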